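# Renormalisation of density-dependent particle systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove convergence to singular stochastic PDEs for a general class of interacting particle systems: lattice Markov chains with arbitrary local transitions, whose rates are smooth functions of the local density. No invariant measure, duality or exact solvability is assumed. In one dimension, every linearly stable conservative chain on $L$ sites with order $L$ particles per site converges, in a moving frame, to the derivative of the KPZ equation. For weakly asymmetric chains with a particle-hole symmetry, an arbitrarily small power of $L$ particles per site suffices. In three dimensions, chains at a cusp point, such as Schlögl's model, converge after tuning one rate to the dynamical $\Phi^4_3$ model.

The proof rests on a change of variables. Up to a negligible error, the chain solves a smooth equation driven by an adapted noise whose moments agree with those of independent Gaussians to arbitrary order and precision. Stochastic estimates for Gaussian noise then transfer to the particle system.

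**Contents.** 1 Introduction. 2 Effective forces and their renormalisation. 3 Gaussian coordinates for a jump process. 4 Convergence of particle systems. 5 Identification of the limits. A Symbolic index.

## 1 Introduction

Kurtz [Kur70, Kur71] proved that a Markov chain which counts a population of size $n$, with rates equal to $n$ times a function of the density, follows an ordinary differential equation up to Gaussian fluctuations. Placing one such population at every site of a lattice produces reaction-diffusion master equations, multi-lane traffic models and block-spin dynamics. Gaussian limit theorems for spatial systems of this kind go back to [Kot86].

The Gaussian description is expected to fail on large scales in two situations. If a one-dimensional system transports a conserved quantity, its fluctuations should solve the stochastic Burgers equation
$$\partial_tu=\mathfrak D\,\partial_x^2u-\partial_x\big(\mathfrak a\,u^2+\varsigma\,\xi\big),\tag{1.1}$$
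the derivative of the KPZ equation. If a three-dimensional system is near a critical point, they should solve the dynamical $\Phi^4_3$ model
$$\partial_tu=\mathfrak D\,\Delta u-\mathfrak g\,u^3+(\infty+\mathfrak m)u+\varsigma\,\xi .\tag{1.2}$$
Here $\xi$ is space-time white noise. The claim that this happens regardless of microscopic details is known as *weak universality*, and it is a principal reason for studying these equations.

Equations (1.1) and (1.2) were solved pathwise in [Hai13, Hai14]. Bruned, Hairer and Zambotti [BHZ19] then constructed the BPHZ renormalisation for general subcritical equations. Together with [CH16, BCCH21], their work gives a general local solution theory. The stochastic estimates have since been reproved in other ways [LOTT24, HS24, Duc25]. These theories take as input a noise whose law is prescribed in advance, and so do the weak universality theorems of [HS17, HQ18, Duc25, GT26].

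A particle system is not of this form. Its noise is a martingale whose law depends on the solution, and its trajectory is a discontinuous function of the underlying clocks. Convergence has therefore been proved by exploiting special structure:

- Results for KPZ use an exact or approximate Cole–Hopf transform [BG97, DT16], or an explicit invariant measure [GJ14, GP18]. Yang [Yan24] needs neither duality nor an invariant measure, for an exclusion process whose configuration-dependent perturbation is of lower order than the asymmetry.
- Results for $\Phi^4$ concern particular reversible Kac models [MW17a, SW18, GMW25]. Their stochastic estimates are obtained diagram by diagram, in three dimensions with the martingale calculus of [GMW24].

The aim of this article is to give a general theorem for particle systems, in which no diagram is estimated individually.

### 1.1 A general class of particle systems

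Fix a finite set $\mathcal J$ of *transitions*. Each $j\in\mathcal J$ has a finitely supported jump $\mathfrak n_j:\mathbb Z^d\to\mathbb Z^q$ and a rate $\lambda_j(\eta)$ depending on finitely many values of $\eta$. We consider the Markov chain $\eta_t:(\mathbb Z/L\mathbb Z)^d\to n^{-1}\mathbb Z^q$ in which, for every $j$ and $x$,
$$\eta\ \longrightarrow\ \eta+n^{-1}\mathfrak n_j(\cdot-x)\qquad\text{at rate}\qquad n\,\lambda_j\big(\eta(x+\cdot)\big).\tag{1.3}$$
Thus $n\eta$ counts particles. The rates may also depend smoothly on $1/n$.

We fix a constant configuration $\bar\eta$ near which the rates are smooth and positive. We assume that it is a zero of the mean-field drift $\sum_{j,x}\lambda_j(\eta(x+\cdot))\,\mathfrak n_j(\cdot-x)$. Let $A$ be the linearisation of this drift at $\bar\eta$. We call the chain *stable* if the symbol of $A$ satisfies
$$\hat A(\omega)=-iv\cdot\omega-\mathfrak D(\omega)+O(|\omega|^3),\qquad \hat A(\omega)+\hat A(\omega)^*\le-c|\omega|^2\quad\text{on }[-\pi,\pi]^d,\tag{1.4}$$
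for some $v\in\mathbb R^d$, some quadratic form $\mathfrak D$ and some $c>0$. The behaviour of the rates far from $\bar\eta$ is immaterial, since the chain does not get there with high probability.

In the rest of the introduction $q=1$ and $\mathfrak D(\omega)=\mathfrak D|\omega|^2$. If $d=1$ and all transitions conserve particles, set $I_j=\sum_xx\,\mathfrak n_j(x)$. Otherwise set $I_j=\sum_x\mathfrak n_j(x)$. Evaluating the rates on constant configurations, define
$$J(\varrho)=\sum_jI_j\lambda_j(\varrho),\qquad\varsigma^2=\sum_jI_j^2\lambda_j(\bar\eta).$$
So $J$ is the mean-field current in the first case, and the net production rate in the second. The fluctuation field is
$$u^L(t,x)=\sqrt{nL}\,\Big(\eta_{L^2t}\big(\lfloor Lx+v_LL^2t\rfloor\big)-\bar\eta\Big).\tag{1.5}$$
We say that $u^L(0)$ *rounds* a function $u_0$ if the following holds. On every lattice segment parallel to the first axis, the initial number of particles is within a fixed constant of the number prescribed by $u_0$ through (1.5). Every $u_0$ has such roundings.

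### 1.2 Overview of results

In the following theorems $u_0$ is a smooth function on the unit torus. Convergence means convergence in law as $L\to\infty$, in the space of distributions on $(0,\infty)\times\mathbb T^d$.

**Theorem 1.1.** *Consider any stable conservative chain with $d=1$ and $n=L$. There exist velocities $v_L\to J'(\bar\eta)$ with the following property. If $u^L(0)$ rounds $u_0$ and $\int u_0=0$, then $u^L$ converges to the Cole–Hopf solution of (1.1) with $\mathfrak a=\frac12J''(\bar\eta)$ and initial condition $u_0$.*

For example, let a particle jump from $x$ to $x+1$ at rate $n\lambda(\eta(x),\eta(x+1))$, where $\lambda$ is any smooth positive function with $\partial_1\lambda>\partial_2\lambda$ at $(\bar\eta,\bar\eta)$. This chain is stable and totally asymmetric. For generic $\lambda$ its invariant measure is not known.

When the asymmetry is weak, the occupation numbers may grow as slowly as any power of $L$.

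**Theorem 1.2.** *Let $d=1$, let $m_0\ge3$ be an integer, and set $n=L^{1/m_0}$ and $\alpha=\sqrt{n/L}$. Consider a conservative chain with rates $\lambda_j^0+\alpha\lambda_j^1$. Assume that the chain with $\alpha=0$ is stable and invariant under $x\mapsto-x$. Assume that, for every $\alpha$, the chain is invariant under this reflection composed with $\eta\mapsto2\bar\eta-\eta$. Then the conclusion of Theorem 1.1 holds with $v_L=0$ and $\mathfrak a=\frac12(J^1)''(\bar\eta)$, where $J^1=\sum_jI_j\lambda^1_j$.*

**Theorem 1.3.** *Let $d=3$, $n=L$ and $v_L=0$. Consider a stable chain which is invariant under $x\mapsto-x$ and has a birth transition $\mathfrak n_{j_0}=\mathbf 1_{\{0\}}$. Assume that $J''(\bar\eta)=0$ and $J'''(\bar\eta)=-6\mathfrak g<0$.*

*For every $\mathfrak m\in\mathbb R$ there exist quadratic polynomials $w_L\to0$ and constants $b_L=o(L)$ with the following property. If $w_L(\eta(0)-\bar\eta)$ is added to $\lambda_{j_0}$ and $u^L(0)$ rounds $u_0+b_L$, then $u^L$ converges to the solution of (1.2) with initial condition $u_0$.*

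The parameter $\mathfrak m$ is normalised in Section 5. The theorem applies to Schlögl's second model [Sch72], in which particles hop independently, are born at rate $n(k_0+k_2\eta^2)$ and die at rate $n(k_1\eta+k_3\eta^3)$. One chooses the constants so that $J(\varrho)=-k_3(\varrho-\bar\eta)^3$. This chain has no symmetry corresponding to $u\mapsto-u$, so that symmetry of (1.2) emerges only in the limit.

All three results follow from Theorem 4.1, which allows several species and reduces convergence to that of finitely many deterministic *couplings*. Its proof has three steps.

- *Renormalisation* (Section 2). We treat lattice equations with a polynomial nonlinearity, whose random coefficients have finite range of dependence. This section is a variant of Duch's flow equation approach [Duc25], which builds on [Pol84, Kup16]; see [DGR23] for a lattice version. We give full proofs because we need random coefficients, a moving frame and an initial layer. The cumulant estimates of [Duc25] are replaced by a moment inequality for independent sums.
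- *Gaussian coordinates* (Section 3). We write the increments of the chain as polynomials in its state and in new variables $W$. The conditional moments of $W$ are Gaussian up to errors $L^{-M}$, with $M$ arbitrary. This is a local, multivariate form of the expansion of Cornish and Fisher [CF38], used as a pathwise change of variables.
- *Transfer* (Section 4). The renormalised objects of Section 2 are polynomials in $W$ of bounded degree. Their moments therefore do not notice that $W$ is neither Gaussian nor independent of the solution. This is moment matching in the spirit of Lindeberg.

The combination of the last two steps is the main new idea.

**Remark 1.4.** We need $n$ to grow like a power of $L$. Systems with bounded occupation numbers, including those in the papers on KPZ and Kac models cited above, are not covered. We do not prove convergence at fixed times, and we do not compute $v_L$, $w_L$ or $b_L$.

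## 2 Effective forces and their renormalisation

### 2.1 Setting

We write $z=(t,x)\in\mathbb R^{1+d}$, $\|z\|=\max\{|t|^{1/2},|x|_\infty\}$ and $D=d+2$. For a multi-index $k$ we set $|k|=2k_0+k_1+\dots+k_d$. Fields are $1$-periodic in space and take values in $E=\mathbb R^q$. We fix
$$(d,\beta)\in\{(1,1),(2,2),(3,2)\},\qquad\sigma=D/2-\beta,\qquad\theta\in(0,1],$$
with $\theta>1/4$ if $d=3$. Here $\beta$ is the order of the integration kernel, $-\sigma$ is the regularity of the solution, and $\theta$ is the gain per order of perturbation theory.

Let $N=\lceil(D+2)/\theta\rceil$. Let $\mathcal I$ consist of $(0,0)$ and the pairs $(i,m)$ with $1\le i\le N$ and $0\le m\le2i$. We order $\mathcal I$ by increasing $i$, and then by decreasing $m$. Set
$$\rho(i,m)=i\theta+m\sigma-D/2 .$$
For $i\ge1$ one has $\rho>-D/2$. One also has $\rho>-2$, except possibly for $(i,m)=(1,0)$.

All objects depend on a microscopic scale $\delta\to0$, which we often suppress. We allow small losses, measured by a parameter $\kappa>0$. The symbol $O(\kappa)$ denotes $\kappa$ times a constant depending only on $d$ and $\theta$, and $\kappa$ is fixed small enough once and for all. Other constants may depend on $\kappa$, but never on $\delta$. We write $\bar\mu=C\mu^{1-\kappa}$, where $C$ may change from line to line.

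**Definition 2.1.** A *vertex of degree $m$* is a distribution $X$ in $(z,z_1,\dots,z_m)$ with values in $L(E^{\otimes m},E)$. It is required to be symmetric in $z_1,\dots,z_m$, invariant under simultaneous translations by $\mathbb Z^d$, and supported in $\{t_j\le t\text{ for all }j\}$. It has *range* $\ell$ if it is supported in $\{\|z_j-z\|\le\ell\text{ for all }j\}$. Testing the last $m$ variables against a field $\phi$ gives a distribution $X(\phi^{\otimes m})$ in $z$.

A *test function at scale $\mu$ around $z_*$* is a function $\Psi(z,z_1,\dots,z_m)$ which vanishes unless $\|z-z_*\|\le\mu$, and satisfies $|\partial^k\Psi|\le\mu^{-D-|k|}$ for $|k|\le r$. We write $\|X\|_{\mu,z_*}$ for the supremum of $|X(\Psi)|$ over these. The integer $r$ is increased finitely many times below, and its final value depends only on $d$ and $\theta$. A partition of unity shows that $\|X\|_{\mu,z_*}$ is bounded by a constant times an average of norms $\|X\|_{\nu,z'}$, for any $\nu\le\mu$. We refer to this as *monotonicity*.

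For random $X$ we write $X\prec_\mu B$ if, for every $p<\infty$,
$$\sup_{z_*}\big\|\,\|X\|_{\mu,z_*}\big\|_{L^p}\le C_p\,B\,\mu^{-O(\kappa)} .$$

Fix a smooth even cutoff $\chi$, equal to $1$ on $\|z\|\le1/4$ and to $0$ on $\|z\|\ge1/2$. Set $\chi_\mu(t,x)=\chi(t/\mu^2,x/\mu)$. We study equations of the form
$$\phi=h+K*f,\qquad f\approx F(\phi)=\sum_{(i,m)\in\mathcal I}\Pi^{i,m}(\phi^{\otimes m}),\tag{2.1}$$
and call $F$ the *bare force*. Derivative bounds in the following assumptions are required up to a fixed, sufficiently large order.

**Assumption 1.** The kernel $K=K^\delta$ is smooth and vanishes if $t\le0$ or $\|z\|\le\delta/2$. It satisfies $|\partial^kK(z)|\lesssim\|z\|^{\beta-D-|k|-O(\kappa)}$ for $\|z\|\le1$. For $\|z\|\ge1/4$ and bounded $t$, it satisfies $|\partial^kK|\lesssim(1+|x|)^{-d-1}$. It converges to a limit $K^0$, with derivatives, locally uniformly away from the origin.

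We set $K_\mu=(1-\chi_\mu)K$ and $\dot K_\mu=-\partial_\mu K_\mu$ for $\mu\in[\delta,1]$, so that $K_\delta=K$.

**Assumption 2.** The field $h$ is deterministic and equals $h_\delta$, where $h_\mu=h_1+\int_\mu^1\dot h_\nu\,d\nu$. The function $h_1$ converges with its derivatives to a limit $h^0$. The function $\dot h_\mu$ is supported in $|t|\le\mu^2$, satisfies $|\partial^k\dot h_\mu|\lesssim\mu^{\theta-\sigma-1-|k|-O(\kappa)}$, and tends to $0$ for each fixed $\mu$.

**Assumption 3.** The random vertices $\Pi^{i,m}$ have range $\bar\delta$ and vanish for $t<-\bar\delta^2$. They satisfy the following conditions.

1. Their restrictions to two sets of base points $z$ at distance more than $\bar\delta$ in $\mathbb R\times\mathbb T^d$ are jointly independent.
2. Their joint law is invariant under a spatial lattice $\epsilon\mathbb Z^d$ with $\epsilon\le\bar\delta$. In the region $t>\bar\delta^2$ it is also invariant under one translation with time component $\delta^2$.
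3. For $i\ge1$ one has $\Pi^{i,m}\prec_\delta\delta^{\rho(i,m)}$.
4. One has $\Pi^{0,0}\prec_\mu\mu^{-D/2}$ for all $\mu\in[\delta,1]$. Tested against any test function, $\Pi^{0,0}$ converges in probability to $\mathbf 1_{t>0}\,\xi^0$, for a white noise $\xi^0$.

We assign order $i$ to $\Pi^{i,m}$ and order $1$ to $\dot h$. The *effective force* $F_\mu(\phi)=\sum\Pi^{i,m}_\mu(\phi^{\otimes m})$ is defined by $F_\delta=F$ and
$$\partial_\mu F_\mu(\phi)=\Big[F_\mu'(\phi)\big(\dot K_\mu*F_\mu(\phi)+\dot h_\mu\big)\Big]_{\le N},\tag{2.2}$$
where the bracket keeps the terms of order at most $N$. Equivalently, as one checks by differentiating in $\mu$,
$$F_\mu(\phi)=\Big[F\big(\phi+(K-K_\mu)*F_\mu(\phi)+h-h_\mu\big)\Big]_{\le N}.\tag{2.3}$$

Write $Q_\mu^{i,m}=\partial_\mu\Pi_\mu^{i,m}$. This vertex is a finite sum of two kinds of terms. In the first, two vertices preceding $(i,m)$ are joined by $\dot K_\mu$. In the second, $\dot h_\mu$ is inserted into $\Pi_\mu^{i-1,m+1}$. Hence (2.2) is solved by induction.

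The vertices $\Pi_\mu^{i,m}$ and $Q_\mu^{i,m}$ inherit the range, support, independence and invariance properties of Assumption 3, with $\bar\delta$ replaced by $\bar\mu$. There is one exception: for $i\ge2$, the term $\dot h$ may destroy spatial invariance in the layer $|t|\le\bar\mu^2$. We call a vertex with these properties *$\mu$-regular*.

**Definition 2.2.** Let $X$ be a regular vertex with index $(i,m)$, $i\ge1$. Use the coordinates $z$ and $\mathbf y=(z_1-z,\dots,z_m-z)$. The distribution $X_k:\psi\mapsto\mathbf EX(\psi(z)\mathbf y^k)$ is periodic for large $t$, and we let $c_k(X)$ be its mean value.

Suppose that $(i,m)=(1,0)$ and $\rho\le-2$. Average $\mathbf EX-c_0\mathbf 1_{t>0}$ over space and take the primitive in time that vanishes at $-\infty$. We let $b(X)$ be the mean value of this primitive for large $t$. In all other cases $b(X)=0$. Finally,
$$(\mathrm{Loc}\,X)(\Psi)=\sum_{\rho+|k|\le0}c_k(X)\int_{t>0}\partial_{\mathbf y}^k\Psi(z,0)\,dz+b(X)\int\Psi(0,x)\,dx .$$
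Only multi-indices with $|k|\le1$ occur in this sum. The *couplings* of the system are the coefficients $c_k^{i,m}$ and $b$ of the vertices $\mathrm{Loc}\,\Pi_1^{i,m}$.

### 2.2 Stochastic estimates

**Lemma 2.3.** *Let $X$ be a random vertex of range $\bar\nu$, and let $\mu\ge\nu$. Assume that $\|X(\Psi)\|_{L^p}\le B$ for every deterministic test function at scale $\mu$. Then, after increasing $r$ by a fixed amount, the $L^p$ norm of $\|X\|_{\mu,z_*}$ is at most $CB\nu^{-O(\kappa)}$. If in addition $X(\Psi)\to0$ in $L^p$ for each $\Psi$, with $\mu$ and $\nu$ fixed, then this norm tends to $0$.*

*Proof.* Cover the relevant part of the support of $X$ by $\nu^{-O(\kappa)}$ boxes of size $\mu$ in all variables. Localise a test function to each box and expand it in a Fourier series. If it has enough derivatives, this writes it as a combination of fixed test functions, with coefficients dominated by a fixed summable sequence. Apply Minkowski's inequality and dominated convergence. ∎

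The next lemma says that everything except $\mathrm{Loc}\,X$ is improved by averaging.

**Lemma 2.4.** *There is $a>0$, depending only on $d$ and $\theta$, with the following property. Let $X$ be $\nu$-regular with index $(i,m)$, $i\ge1$, and assume that $X\prec_\nu\nu^\rho$. Then $|c_k(X)|\lesssim\nu^{\rho+|k|-O(\kappa)}$, $|b(X)|\lesssim\nu^{\rho+2-O(\kappa)}$, and*
$$X-\mathrm{Loc}\,X\prec_\mu\mu^\rho(\nu/\mu)^a,\qquad\mu\in[\nu,1].$$

*Proof.* Put $\ell=\bar\nu$. We omit factors $\nu^{-O(\kappa)}$, which can be absorbed at the end by decreasing $a$. The bounds on $c_k$ and $b$ follow by testing at scale $\ell$. For $\mu\le\ell$, the last claim follows from these bounds and monotonicity. So let $\mu\ge\ell$. By Lemma 2.3 it suffices to consider one test function $\Psi$ at scale $\mu$.

*The fluctuation.* A partition of unity in $z$ splits $\Psi$ into $O((\mu/\ell)^D)$ pieces, each equal to $(\ell/\mu)^D$ times a test function at scale $\ell$. The corresponding random variables fall into $O(1)$ families of independent ones. By the Marcinkiewicz–Zygmund inequality,
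$$\|X(\Psi)-\mathbf EX(\Psi)\|_{L^p}\lesssim\nu^\rho(\ell/\mu)^{D/2}.$$
This suffices, since $\rho+D/2>0$.

*The mean when $\rho>-2$.* Expand $\Psi$ in $\mathbf y$, keeping the terms with $|k|\le1$. The remainder contributes $O(\nu^\rho(\ell/\mu)^2)$. It remains to test the distributions $X_k$, which have size $\nu^\rho\ell^{|k|}$ at scale $\ell$, against functions of size $\mu^{-|k|}$ times a test function.

Separate the layer $|t|\lesssim\ell^2$ with a smooth cutoff at scale $\ell$. The layer occupies a fraction $O((\ell/\mu)^2)$ of the support of $\Psi$, so it also contributes $O(\nu^\rho(\ell/\mu)^2)$. Outside the layer, the spatial average of $X_k$ has period $\delta^2$, and the rest has spatial period $\epsilon$ and mean zero. Hence
$$X_k-c_k=\partial_tY_0+\Delta Y_1,$$
where $Y_0$ and $Y_1$ are periodic and smaller than $X_k$ by a factor $\ell^2$. Integrating by parts gains $(\ell/\mu)^2$ again, because derivatives falling on the cutoff produce only layer terms.

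The terms with $\rho+|k|>0$ are omitted from $\mathrm{Loc}\,X$, and contribute $O(\nu^\rho(\ell/\mu)^{|k|})$. All these bounds have the required form.

*The mean when $\rho\le-2$.* Here $(i,m)=(1,0)$, and $\mathbf EX$ is spatially periodic at all times. Integrating twice in space and in time gives
$$\mathbf EX=c_0\mathbf 1_{t>0}+b\,\delta_{t=0}+\partial_t^2Y_0+\Delta^2Y_1,$$
with $Y_0$ and $Y_1$ of size $\nu^\rho\ell^4$. We gain $(\ell/\mu)^4$, and $\rho+4>0$. ∎

**Proposition 2.5.** *Suppose that Assumptions 1–3 hold and that the couplings converge as $\delta\to0$. Then, for $\mu\in[\delta,1]$,*
$$\Pi_\mu^{i,m}\prec_\mu\mu^{\rho(i,m)},\qquad Q_\mu^{i,m}\prec_\mu\mu^{\rho(i,m)-1}.\tag{2.4}$$
*For fixed $\mu$, these vertices converge in every $L^p$ for the norms $\|\cdot\|_{\mu,z_*}$. The limits satisfy (2.2) with $\dot h=0$. They are measurable functions of $\xi^0$, determined by $K^0$ and the limiting couplings.*

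*Proof.* We use induction on $\mathcal I$. The vertex $\Pi^{0,0}_\mu$ does not depend on $\mu$, and is covered by Assumption 3 and Lemma 2.3.

Consider a term of $Q_\nu^{i,m}$ in which an outer vertex $X$ of degree $\rho_1$ is joined to an inner vertex $X'$ of degree $\rho_2$. Take a test function with $2r$ derivatives, and apply $X'$ first, with the other variables frozen. The result is a test function for $X$, multiplied by at most $\nu^{\beta-1-O(\kappa)}\sup_{z'}\|X'\|_{\nu,z'}$. Here $z'$ ranges over a ball of radius $\bar\nu$, so the supremum costs only $\nu^{-O(\kappa)}$ in $L^p$.

Since $\rho_1+\rho_2+\beta=\rho(i,m)$, Hölder's inequality gives the second bound in (2.4). The terms containing $\dot h$ are bounded in the same way. The same argument shows that $Q_\nu^{i,m}$ converges for fixed $\nu$. Then $\mathrm{Loc}\,Q_\nu^{i,m}$ converges too. Indeed, its coefficients are values of $\mathbf EQ_\nu^{i,m}$ on fixed test functions, up to errors that vanish with the periods.

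Dropping the index $(i,m)$, we have
$$\Pi_\mu=(\Pi_\delta-\mathrm{Loc}\,\Pi_\delta)+\int_\delta^\mu(Q_\nu-\mathrm{Loc}\,Q_\nu)\,d\nu+\mathrm{Loc}\,\Pi_1-\int_\mu^1\mathrm{Loc}\,Q_\nu\,d\nu .$$
Apply Lemma 2.4 to $\Pi_\delta$ and to $\nu Q_\nu$. The first term is $\prec_\mu\mu^\rho(\delta/\mu)^a$, and the first integrand is $\prec_\mu\mu^\rho(\nu/\mu)^a\nu^{-1}$. The last two terms are $\prec_\mu\mu^\rho$, because they involve only coefficients with $\rho+|k|\le0$, where $b$ counts as $|k|=2$. This proves (2.4). The first term tends to zero, and the others converge by dominated convergence. ∎

**Remark 2.6.** The proof shows how to choose counterterms. The difference between a coupling and its bare value $c_k(\Pi_\delta^{i,m})$ depends only on the bare vertices preceding $(i,m)$. If the preceding couplings are bounded, this difference is $O(\delta^{\rho+|k|-O(\kappa)})$. A local term of this size can be added to $\Pi^{i,m}$ without violating Assumption 3. Proceeding along $\mathcal I$, one can therefore give the couplings any prescribed values. The same holds for $b$. Prescribing them is the analogue of the BPHZ normalisation of [BHZ19].

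Let $\bar\kappa$ be a sufficiently large fixed multiple of $\kappa$, and set
$$\|\Pi\|_T=\max_{i,m}\ \sup_{\mu}\ \sup_{t_*\le T}\ \mu^{\bar\kappa-\rho(i,m)}\|\Pi_\mu^{i,m}\|_{\mu,z_*}.$$

**Lemma 2.7.** *Assume that the bounds (2.4) hold for each deterministic test function and one exponent $p\ge D/\kappa$. Then $\|\Pi\|_T$ is bounded in $L^p$, uniformly in $\delta$.*

*Proof.* Use Lemma 2.3 and a union bound over $O(\mu^{-D})$ base points, which costs $\mu^{-D/p}$. Then sum over dyadic $\mu$. Intermediate scales are controlled by monotonicity and the bound on $Q$. ∎

### 2.3 Solutions

This subsection is deterministic. For a function $\phi$, let
$$\|\phi\|_{C^r_\mu,T}=\max_{|k|\le r}\mu^{|k|}\sup_{t\le T}|\partial^k\phi| .$$
For a distribution $f$, let $\|f\|_{\mu,T}$ be its supremum over test functions at scale $\mu$ supported in $\{t\le T\}$. Set $\bar\sigma=\sigma+\theta/8$, and
$$\phi_\mu=h_\mu+K_\mu*f,\qquad\langle f\rangle_T=\sup_\mu\mu^{\bar\sigma}\|\phi_\mu\|_{C^r_\mu,T},\qquad T_R=\inf\{t:\langle f\rangle_t\ge R\}.$$

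A sequence $f^\delta$, vanishing for $t<-\bar\delta^2$, is an *approximate solution* if for all $R$ and $T$,
$$\|f^\delta-F(\phi_\delta)\|_{\delta,\,T\wedge T_R}\to0 .\tag{2.5}$$
A *limit solution* on $\{t<T\}$ is a distribution $f$, vanishing for $t<0$, such that for every $t<T$,
$$\langle f\rangle_t<\infty\qquad\text{and}\qquad\lim_{\mu\to0}\|f-F_\mu(\phi_\mu)\|_{\mu,t}=0 .$$
Here the limiting objects are used and $\mu$ ranges over $(0,1]$. We then set $u=h^0+K^0*f$.

**Proposition 2.8.** *Assume that $\|\Pi^\delta\|_T$ is bounded for each $T$, that $\Pi^\delta_\mu$ converges weakly for each $\mu$, and that $f^\delta$ is an approximate solution. Then there is a unique maximal limit solution $f$, defined up to a time $T^*>0$. For $T<T^*$, the quantities $\langle f^\delta\rangle_T$ are bounded for small $\delta$, and $f^\delta\to f$ weakly on $\{t<T\}$. Conversely, $T^*\ge T$ whenever $\liminf\langle f^\delta\rangle_T<\infty$.*

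*Proof.* *Step 1: a priori bounds.* Suppose that $\langle f\rangle_T\le R$, and suppress $T$ in the norms. Vertices and kernels are causal, so only the restriction of $\phi_\mu$ to $\{t\le T\}$ matters. It can be extended beyond $T$ by reflection, with comparable norms. Let $F^i_\mu$ be the part of order $i$. Since $m\le2i$ and $\kappa$ is small, we have for $i\ge1$
$$\|F_\mu^i(\phi_\mu)\|_\mu\lesssim\mu^{-D/2+2i\theta/3},\qquad\|(F^i_\mu)'(\phi_\mu)(\dot K_\mu*g)\|_\mu\lesssim\mu^{-1+i\theta/2}\|g\|_\mu .\tag{2.6}$$

Set $\zeta_\mu=f-F_\mu(\phi_\mu)$. By (2.2),
$$\partial_\mu\zeta_\mu=F_\mu'(\phi_\mu)(\dot K_\mu*\zeta_\mu)+H_\mu ,\tag{2.7}$$
where $H_\mu$ collects the terms discarded in (2.2). Our choice of $N$ gives $\|H_\mu\|_\mu\lesssim1$. By monotonicity,
$$\|\zeta_\mu\|_\mu\lesssim\|\zeta_\delta\|_\delta+\mu+\int_\delta^\mu\nu^{-1+\theta/2}\|\zeta_\nu\|_\nu\,d\nu .$$
Gronwall's inequality yields $\|\zeta_\mu\|_\mu\lesssim\mu+\|\zeta_\delta\|_\delta$. For limit solutions the same bound holds without the last term.

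It follows that $\|f\|_\mu\lesssim\mu^{-D/2-\bar\kappa}$. Integrating $\dot K_\nu*f+\dot h_\nu$ over $\nu\in[\mu,1]$, we obtain
$$\|\phi_\mu\|_{C^{r+2}_\mu}\lesssim\mu^{-\bar\sigma+\theta/16}.\tag{2.8}$$
In particular $t\mapsto\langle f\rangle_t$ is Hölder continuous on $\{t\le T\}$, uniformly in $\delta$.

*Step 2: uniqueness.* Let $f$ and $\tilde f$ be limit solutions which agree up to time $t_0$. Let $\Delta$ be the supremum over $\mu$ of $\mu^{\bar\sigma}\|\phi_\mu-\tilde\phi_\mu\|_{C^r_\mu,t_0+s}$. Taking differences in (2.6) and (2.7) gives $\|\zeta_\mu-\tilde\zeta_\mu\|_\mu\lesssim\mu\Delta$. Hence $\|f-\tilde f\|_\mu\lesssim\mu^{-D/2+\theta/2}\Delta$.

The function $\dot K_\nu*(f-\tilde f)$ vanishes for $t\le t_0$. Using one more time derivative, we gain a factor $\min\{1,s/\nu^2\}\le(s/\nu^2)^{\theta/4}$ in its norm. The same applies to $K_1*(f-\tilde f)$. Integrating over $\nu$ gives $\Delta\lesssim s^{\theta/4}\Delta$. So $\Delta=0$ for small $s$, and we can iterate.

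*Step 3: convergence.* Fix $R$ and $T$, and pass to a subsequence along which $T\wedge T_R$ converges to some $T'$. If $R$ is larger than the norm of $h^0$, then $T'>0$, by the uniform continuity from Step 1.

By Step 1 and Arzelà–Ascoli, along a further subsequence $f^\delta$ converges weakly on $\{t<T'\}$, and each $\phi_\mu$ converges locally in $C^r$. The bound on $\zeta_\mu$ passes to the limit, so the limit is a limit solution. By (2.8), $\langle f^\delta\rangle_t\to\langle f\rangle_t$ for $t<T'$. This proves existence and the last assertion.

Finally let $T<T^*$ and $R>\langle f\rangle_T$. By uniqueness and uniform continuity, $\langle f^\delta\rangle_{T\wedge T_R}<R$ for small $\delta$. Hence $T_R>T$, and the convergence follows. ∎

### 2.4 Mollified equations

Let $q=1$ and let $P$ be the heat kernel of $\partial_t-\mathfrak D\Delta$. Let $\mathcal B=1$ if $\beta=2$ and $\mathcal B=-\partial_x$ if $\beta=1$, and set $K^0=\mathcal BP$. Let $\xi_\delta$ be the convolution of $\xi^0$ with an even, compactly supported mollifier at scale $\delta$. Consider
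$$\partial_tu_\delta=\mathfrak D\Delta u_\delta+\mathcal B\big(\mathcal P(u_\delta)+\xi_\delta\big),\qquad u_\delta(0)=u_0,\tag{2.9}$$
where $\mathcal P(u)=\sum p_{i,m}u^m$. The sum is over $i\ge1$ with $\rho(i,m)\le0$, and we require $|p_{i,m}|\lesssim\delta^{\rho(i,m)-O(\kappa)}$.

Let $h$ be a smooth extension of $P_tu_0$ to negative times, with $\dot h=0$. Put $K=(1-\chi_{2\delta})K^0$. Define the bare force, order by order, by
$$F(\phi)=\mathbf 1_{t>0}\Big[\mathcal P\big(\phi+(K^0-K)*F(\phi)\big)+\xi_\delta\Big]_{\le N}.\tag{2.10}$$
Since $\|K^0-K\|_{L^1}\lesssim\delta^\beta$, Assumptions 1–3 hold. By (2.3), the force $F_1$ solves (2.10) with $K^0-K$ replaced by $\chi K^0$.

**Lemma 2.9.** *Assume that the couplings of (2.10) converge. Assume also that $u_\delta$ converges in law in $C([0,T],C^{-\bar\sigma})$ for every $T$. Then $T^*=\infty$ almost surely, and $u$ has the law of $\lim u_\delta$.*

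*Proof.* Set $f=\mathbf 1_{t>0}(\mathcal P(u_\delta)+\xi_\delta)$ and $\phi=h+K*f$. Then $f$ is a fixed point of
$$g\mapsto\mathbf 1_{t>0}\big(\mathcal P(\phi+(K^0-K)*g)+\xi_\delta\big).$$
Before time $T\wedge T_R$, this causal map has Lipschitz constant $O(\delta^{\theta/2})$ on the ball $\{|g|_\infty\le\delta^{-\beta-\bar\sigma}\}$. With high probability, $F(\phi)$ lies well inside this ball and is a fixed point up to $O(\delta)$. By continuity in time, $f$ stays in the ball, and $|f-F(\phi)|_\infty=O(\delta)$. So (2.5) holds in probability.

Next, $K_\mu=\mathcal B\tilde P_\mu$ for a smooth causal kernel $\tilde P_\mu$ which agrees with $P$ outside $\{\|z\|\le\mu\}$. For $\beta=1$ this uses that $K_\mu$ is odd in $x$. Hence
$$\phi_\mu=h+\big((\partial_t-\mathfrak D\Delta)\tilde P_\mu\big)*\big(\mathbf 1_{t>0}(u_\delta-h)\big).$$
The kernel on the right is a bump function at scale $\mu$. So $\langle f\rangle_T$ is bounded in probability. Now apply Proposition 2.5, Lemma 2.7, Skorokhod's representation theorem and Proposition 2.8. ∎

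## 3 Gaussian coordinates for a jump process

We return to the chain (1.3), and set
$$\epsilon=1/L,\qquad\gamma=n^{-1/2}=\epsilon^\theta,\qquad\tau=\epsilon^\kappa,\qquad y=\gamma^{-1}(\eta-\bar\eta).$$
The chain will be observed at multiples of the time step $\tau$.

We allow the rates to depend smoothly on finitely many parameters $w_l=\hat w_l\gamma^{o_l}$, with integers $o_l\ge1$ and $|\hat w_l|\le\epsilon^{-O(\kappa)}$. One of them is $1/n$. If $o_l=1$, we require $\partial_{w_l}\lambda_j=0$ at $(\bar\eta,0)$. The operator $A$ and the numbers $\bar\lambda_j=\lambda_j(\bar\eta)$ refer to $w=0$. We modify the rates away from $\bar\eta$ so that they are positive and bounded, with bounded derivatives, on all real configurations.

Write $e=(j,x)$ for a transition at a site, with jump $\mathfrak n_e$ and rate $n\lambda_e$. Taylor expansion gives
$$\mathfrak r_e:=\gamma^{-1}(\lambda_e-\bar\lambda_e)\sim\sum_{i\ge0}\gamma^i\mathfrak r_{e,i}(y).$$
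Here $\mathfrak r_{e,i}$ is a polynomial of degree at most $i+1$, the term $\mathfrak r_{e,0}$ is linear, and $\sum_e\mathfrak r_{e,0}(y)\mathfrak n_e=Ay$.

We call a formal power series *local* if its coefficients are polynomials, covariant under translations, each of which vanishes unless its indices are at bounded distance and depends only on variables at bounded distance from them. We call it an *asymptotic expansion* of a quantity if, for each $M$, a long enough truncation gives an error $O(\epsilon^M)$. This is required uniformly in the indices and over *good* states, meaning those with $|y|_\infty\le\gamma^{-1/4}$.

### 3.1 Expansion of one step

Let $\mathcal N_e(t)$ count the occurrences of $e$ up to time $t$, and set $X_e(t)=\gamma(\mathcal N_e(t)-n\bar\lambda_et)$. Since $\sum_e\bar\lambda_e\mathfrak n_e=0$,
$$y(t)=y+\sum_eX_e(t)\,\mathfrak n_e .\tag{3.1}$$

**Lemma 3.1.** *The joint cumulants of $X(\tau)$ have local asymptotic expansions in $(\gamma,\tau)$, with no term of order $\tau^0$. For a cumulant of order $p$, the coefficient of $\gamma^i$ has the following properties.*

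1. *It has degree at most $i+2-p$ in $y$, and vanishes if this number is negative.*
2. *It depends only on $\mathfrak r_{\cdot,0},\dots,\mathfrak r_{\cdot,i}$. For $i\ge1$, a term of degree $m$ in $\mathfrak r_{\cdot,i}$ enters linearly, and contributes terms of degree at most $m+1-p$.*

*The coefficient of $\gamma^0\tau$ in the covariance is $\bar\lambda_e\mathbf 1_{e=e'}$.*

*Proof.* Let $S(t,y,\vartheta)=\log\mathbf E_y\exp(\vartheta\cdot X(t))$. Put
$$\nabla_eS=\gamma^{-1}\big(S(y+\gamma\mathfrak n_e)-S(y)\big),\qquad\Theta_e=\vartheta_e+\nabla_eS .$$
Using $\sum_e\bar\lambda_e\mathfrak n_e=0$, the backward equation can be written as
$$\partial_tS=\sum_e\Big[\mathfrak r_e\Theta_e+\lambda_e\frac{e^{\gamma\Theta_e}-1-\gamma\Theta_e}{\gamma^2}+\bar\lambda_e\frac{\nabla_eS-\partial_{\mathfrak n_e}S}{\gamma}\Big],\qquad S(0)=0 .\tag{3.2}$$
No negative power of $\gamma$ appears when the right-hand side is expanded. So (3.2) determines a formal series in $(\gamma,t)$. By induction on the power of $t$, it is local, and the coefficient of $\gamma^i$ has joint degree at most $i+2$ in $(y,\vartheta)$. This gives the first property.

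At order $\gamma^0$, the function $\Theta_e$ is linear in $\vartheta$ and independent of $y$. The term $\mathfrak r_{\cdot,i}$ first enters at order $\gamma^i$, through the source $\mathfrak r_{e,i}\Theta_e$. The linearised equation at order $\gamma^0$ does not increase the joint degree. This gives the second property. The last claim is read off from (3.2).

It remains to show that the series is asymptotic. Consider local functions which are polynomial in $\gamma X$, with coefficients that are smooth in $(\eta,w,\gamma)$ and have bounded derivatives. The generator acts on them by difference quotients, and so preserves this class. Hence a moment of $X(\tau)$ of order $p$ equals its Taylor polynomial in time of degree $J$, up to $O(\tau^{J}\gamma^{-p})$. This is negligible for large $J$.

Each Taylor coefficient is $\gamma^{-p}$ times a smooth function of $(\gamma y,w,\gamma)$. These arguments are $O(\gamma^{1/2})$ on good states, so the function can itself be expanded with negligible error. Cumulants are polynomials in moments, which completes the proof. ∎

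Normalise the increments by
$$Y_e=\frac{X_e(\tau)-\mathbf E_yX_e(\tau)}{\sqrt{\tau\bar\lambda_e}},\qquad s=\gamma\tau^{-1/2}.$$
A cumulant of $Y$ of order $p\ge2$ is a sum of terms proportional to
$$\gamma^i\tau^{j-p/2}=s^i\,\tau^{\,j-1+(i+2-p)/2},\qquad j\ge1,\quad i\ge p-2 .$$
So the cumulants of $Y$ are local power series in $(s,\tau^{1/2})$. Their constant terms are the cumulants of a family $Z$ of independent standard Gaussians. Only finitely many cumulants contribute to each monomial. The coefficient of $s^i$ has degree at most $i$ in $y$, so on good states each power of $s$ gains at least $\gamma^{1/2}$.

### 3.2 The change of variables

**Lemma 3.2.** *There is a local series $\mathcal G_e(Y,y)=Y_e+\dots$ in $(s,\tau^{1/2})$ such that $\mathcal G(Y,y)$ has, as a formal series, the cumulants of $Z$. It has a local formal inverse $\mathcal H_e(W,y)=W_e+\dots$.*

*In both series, the coefficient of $s^0$ is linear and independent of $y$, and the coefficient of $s^i$ has degree at most $i$ in $y$. The latter depends only on $\mathfrak r_{\cdot,0},\dots,\mathfrak r_{\cdot,i}$, and a term of degree $m$ in $\mathfrak r_{\cdot,i}$ contributes to it with degree less than $m$. The construction commutes with the symmetries of the chain.*

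*Proof.* By the formula of Leonov and Shiryaev [LS59], the joint cumulants of polynomials in $Y$ are sums over connected diagrams built from cumulants of $Y$. Apply this to a local series which is the identity plus terms of positive degree in $(s,\tau^{1/2})$. A diagram of total degree $l$ contains at most $l$ elements other than the identity map and the unit covariance, and each of these has bounded valence and diameter. So the new cumulants are again local series, and only finitely many of them contribute in each degree.

Suppose that $\mathcal G$ has been constructed so that the cumulants are correct below degree $l$. Let $\mathcal T_p(e_1,\dots,e_p)$ be the part of degree $l$ of the $p$-th cumulant. Subtract from $\mathcal G_e$ the local polynomial
$$\sum_p\frac1{p!}\sum_{e_2,\dots,e_p}\mathcal T_p(e,e_2,\dots,e_p)\,\mathrm{He}_{e_2\dots e_p}(Y),$$
where $\mathrm{He}$ denotes the multivariate Hermite polynomials. In degree $l$, the effect of this change is computed with $Y$ replaced by $Z$. Since
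$$\mathbf E\big[\mathrm{He}_{e_2\dots e_p}(Z)\,e^{\vartheta\cdot Z}\big]=\vartheta_{e_2}\cdots\vartheta_{e_p}\,\mathbf Ee^{\vartheta\cdot Z},$$
the cumulant generating function decreases by $\sum_p\mathcal T_p(\vartheta^{\otimes p})/p!$. This cancels the defect in degree $l$, and leaves lower degrees unchanged.

The inverse is found degree by degree. At order $s^0$ only $\mathcal T_2$ occurs. The remaining properties follow from Lemma 3.1, since they are preserved by sums of products. No choice was made, so symmetries are respected. ∎

Let $y_k$ be the state at time $k\tau$. Let $X_k$ and $Y_k$ be the increments of the following step.

**Proposition 3.3.** *For every $M_0$ there is a finite truncation $\mathcal H^\circ$ of $\mathcal H$ with the following property. For every $M$, after enlarging the probability space and the filtration $(\mathcal F_k)$, there exist $\mathcal F_{k+1}$-measurable variables $W_{k,e}$ such that:*

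1. *all conditional moments of $W_k$ given $\mathcal F_k$, of order at most $M$, equal those of $Z$ up to $O(\epsilon^M)$;*
2. *if $y_k$ is good, then $Y_{k,e}-\mathcal H^\circ_e(W_k,y_k)=O(\epsilon^{M_0})$ in every conditional $L^p$ norm.*

*Consequently, all joint moments of $(W_{k,e})_{k,e}$ of order at most $M$ equal those of independent standard Gaussians up to $O(\epsilon^M)$, uniformly in the indices.*

*Proof.* If $y_k$ is not good, let $W_k$ consist of fresh standard Gaussians. Otherwise, set $W_k=\mathcal G^\bullet(Y_k,y_k)$, where $\mathcal G^\bullet$ is a truncation whose length depends on $M$ and $M_0$.

A moment of $W_k$ is a finite combination of moments of $Y_k$. By Lemma 3.1 these are bounded, and are given by their formal series up to arbitrary precision. So Lemma 3.2 gives the first claim.

The difference $\mathcal H^\circ\circ\mathcal G^\bullet-\mathrm{id}$ is a polynomial in $Y$. Its coefficients have degree in $(s,\tau^{1/2})$ at least the length of the shorter truncation. This gives the second claim, with $\mathcal H^\circ$ independent of $M$. The final assertion follows by conditioning successively on the steps involved, starting with the latest. ∎

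## 4 Convergence of particle systems

Consider a stable chain with $q$ species. If $d\in\{2,3\}$, take $\beta=2$ and $\iota_j=\mathfrak n_j$. If $d=1$, take $\beta=1$, assume that the chain is conservative, and write
$$\mathfrak n_j(x)=\iota_j(x-\tfrac12)-\iota_j(x+\tfrac12)$$
with $\iota_j$ finitely supported. The fluctuation field $u^L$ is defined by (1.5), with prefactor $n^{1/2}L^\sigma$ and $v_L=v$. Its values on the lattice are $\epsilon^{-\sigma}y$. Set $\delta=\epsilon\sqrt\tau$, so that one step lasts a macroscopic time $\delta^2$.

### 4.1 The equation solved by the chain

Let $X^0_e(y)=\int_0^\tau\mathfrak r_{e,0}(e^{tA}y)\,dt$, which is the part of $\mathbf E_yX_e(\tau)$ of order $\gamma^0$. Define
$$f_k=\tau^{-1}\epsilon^{-D/2}\sum_e\iota_e\big(X_{k,e}-X^0_e(y_k)\big).\tag{4.1}$$
By (3.1), the field $u_k=\epsilon^{-\sigma}y_k$ satisfies exactly
$$u_{k+1}=e^{\tau A}u_k+\delta^2\mathcal B_\epsilon f_k .\tag{4.2}$$
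Here $\mathcal B_\epsilon=1$ if $\beta=2$, and $-\mathcal B_\epsilon$ is the difference quotient with mesh $\epsilon$ if $\beta=1$. We place the site $x$ at step $k$ at the point $(k\delta^2,\epsilon(x-vk\tau))$. We view $f$ as the measure with mass $\delta^2\epsilon^df_k(x)$ at that point.

*The kernel.* Let $\varpi$ be a smooth even function supported in $(-3\pi/2,3\pi/2)^d$, whose translates by $2\pi\mathbb Z^d$ sum to $1$. Let $\chi^+$ be smooth, equal to $0$ on $(-\infty,1/2]$ and to $1$ on $[1,\infty)$. Set
$$K(\epsilon^2t,\epsilon x)=\epsilon^{\beta-D}\chi^+(t/\tau)\int e^{i\omega\cdot(x+vt)}\,e^{(t-\tau)\hat A(\omega)}\,\hat B(\omega)\,\varpi(\omega)\,\frac{d\omega}{(2\pi)^d},$$
where $\hat B=1$ if $\beta=2$ and $\hat B(\omega)=-2i\sin(\omega/2)$ if $\beta=1$. On the lattice, this is the Green's function of (4.2).

By (1.4), the symbol $\hat A(\omega)+iv\cdot\omega$ vanishes to second order and is dissipative. Integration by parts in $\omega$ therefore gives heat kernel bounds for $t\ge1$, and rapid decay in $x$ for $t\le1$. Derivatives of $\chi^+$ cost only powers of $\tau$. So Assumption 1 holds with $K^0=\mathcal BP$, where $P$ is the heat kernel with symbol $e^{-t\mathfrak D(\omega)}$.

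*The initial condition.* We assume that $u^L(0)$ rounds $u_0+b_L$, where $u_0$ is smooth. The constant $b_L$ is zero unless $\rho(1,0)\le-2$, in which case $|b_L|\le\delta^{\rho(1,0)+2-O(\kappa)}$. We treat the three parts of the initial condition as follows.

- The linear evolution of $u_0$, extended smoothly to $t<0$, goes into $h_1$.
- The constant $b_L$ is added to $f$ and to $\Pi^{1,0}$, as a source at time $-\delta^2$. It shifts the coupling $b$ by $b_L$.
- The rounding error is evolved with the kernel above, taken with $\beta=2$, and split into scales by the cutoffs $\chi_\mu$. This defines $\dot h_\mu$ and the rest of $h_1$.

One particle corresponds to $\epsilon^{\theta-\sigma}$ in the units of $u$. Summation by parts shows that the rounding error, tested in space at scale $\mu\ge\epsilon$, is $O(\epsilon^{\theta-\sigma}\epsilon/\mu)$. This is $O(\mu^{\theta-\sigma})$ and tends to zero for fixed $\mu$, so Assumption 2 holds. By (4.2), the function $\phi=h+K*f$ equals $u_k$ at the lattice points.

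*The bare force.* Fix $M_0$ large. In (4.1), write $X=\mathbf E_yX+\sqrt{\tau\bar\lambda}\,Y$. Replace $\mathbf E_yX-X^0$ by its expansion with accuracy $\epsilon^{M_0}$, and replace $Y$ by $\mathcal H^\circ(W,y)$. Substitute $y=\epsilon^\sigma\phi$. For $i\le N$, let $\Pi^{i,m}[W]$ be the part which is of order $\gamma^i$ and of degree $m$ in $\phi$.

We have $m\le i+1$. The coefficients of $\Pi^{i,m}[W]$ are $\epsilon^{\rho(i,m)-O(\kappa)}$ times local polynomials in the variables $W$ of a single step.

The *Gaussian system* is obtained by taking for $W$ independent standard Gaussians $\tilde W$. We realise these as normalised averages, over the lattice cells, of independent white noises $(\xi_j)_{j\in\mathcal J}$. Then Assumption 3 holds, with
$$\xi^0=\sum_j\sqrt{\bar\lambda_j}\,I_j\,\xi_j,\qquad I_j=\sum_x\iota_j(x).$$
By the *couplings of the chain* we mean those of its Gaussian system.

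**Theorem 4.1.** *Assume that the couplings of the chain converge. Let $(u,T^*)$ be the maximal limit solution determined by $K^0$, $u_0$, $\xi^0$ and the limiting couplings. Then $T^*>0$ almost surely. Every subsequence has a further subsequence along which the chains can be coupled with $\xi^0$ so that the following holds. For every test function $\psi$, one has $u^L(\psi)\to u(\psi)$ in probability on the event that $\psi$ is supported in $\{0<t<T^*\}$.*

*In particular, if $T^*=\infty$ almost surely, then $u^L$ converges in law to $u$.*

### 4.2 Proof of Theorem 4.1

*Step 1: transfer of the bounds.* Let $\Psi$ be a test function at scale $\mu\in[\delta,1]$. The components of $\Pi_\mu^{i,m}[W](\Psi)$ and $Q_\mu^{i,m}[W](\Psi)$ are polynomials in $W$. Their degrees are bounded by some $n_0$, and the sums of the absolute values of their coefficients are bounded by $\epsilon^{-C_0}$. The numbers $n_0$ and $C_0$ depend on $M_0$, but not on the parameter $M$ of Proposition 3.3.

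Fix an even $p\ge D/\kappa$, and then take $M$ much larger than $p(n_0+C_0)$. By Proposition 3.3, the $p$-th moments of these polynomials differ from those of the Gaussian system by an arbitrarily high power of $\epsilon$. The Gaussian system satisfies (2.4), by Proposition 2.5. So Lemma 2.7 shows that $\|\Pi[W]\|_T$ is bounded in $L^p$.

*Step 2: convergence of the effective force.* For smooth compactly supported $\psi$, set
$$\xi_j[W](\psi)=(\delta^2\epsilon^d)^{1/2}\sum_{k,x}\psi\,W_{k,(j,x)},$$
with $\psi$ evaluated at the lattice points. The conditional means of the summands are negligible, and their conditional second and fourth moments are asymptotically Gaussian. By the martingale central limit theorem, $(\xi_j[W])_j$ converges in law to $(\xi_j)_j$.

Fix $\mu$ and $\Psi$, and let $\Pi_\mu(\Psi)$ be the limit given by Proposition 2.5. It is an $L^2$ limit of Gaussian polynomials of degree at most $n_0$. So for each $\varepsilon>0$ there is a polynomial $\mathcal R$ of degree at most $n_0$, in finitely many variables $\xi_j(\psi)$, which approximates it to within $\varepsilon$ in $L^2$. Consequently
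$$\limsup_{L\to\infty}\mathbf E\big|\Pi_\mu[\tilde W](\Psi)-\mathcal R(\xi[\tilde W])\big|^2\le\varepsilon^2 .$$
This is the expectation of a polynomial of degree at most $2n_0$, so the same bound holds with $W$ in place of $\tilde W$. It follows that the variables $\Pi_\mu[W](\Psi)$ converge jointly in law to the $\Pi_\mu(\Psi)$.

*Step 3: the error term.* Before time $T_R$ we have $|y_k|_\infty\le R\epsilon^\sigma\delta^{-\bar\sigma}\le\gamma^{-1/4}$, so the state is good. By Lemma 3.1 and Proposition 3.3, the errors made in defining the bare force are then of two kinds.

The truncations contribute $O(\epsilon^{M_0-D})$ at each lattice point. The discarded terms of order greater than $N$ contribute
$$O\big(\epsilon^{-D/2-\theta/4-O(\kappa)}\gamma^{(N+1)/2}\big)=O(\epsilon^{1/2}).$$
Both bounds hold in every $L^p$. A union bound over the lattice points shows that (2.5) holds in probability.

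*Step 4: passage to the limit.* Apply Skorokhod's theorem along a subsequence. We apply it jointly to the norms in Step 1, the errors in Step 3, the noise, and the variables in Step 2 for rational $\mu$ and countably many $\Psi$. Convergence for all $\mu$ and $\Psi$ then follows from the uniform bounds. By Proposition 2.8, the measures $f$ converge to the limit solution on $\{t<T^*\}$.

On $[0,T]$ with $T<T^*$, all the states $y_k$ are good for large $L$. With overwhelming probability, each transition occurs at most $Cn\tau$ times at each site during each step. So $|\eta-\bar\eta|_\infty\le C\tau+\gamma^{3/4}$ throughout, and the modification of the rates in Section 3 is never felt.

Write $u^L(\psi)=\int G(t)\,dt$, where $G(t)$ is the spatial integral of $\psi u^L$ at time $t$. The sum $\delta^2\sum_kG(k\delta^2)$ is a Riemann sum for $\psi\,(h+K*f)$. Moving $K$ onto $\psi$, we see that $f$ is tested against functions which converge smoothly to the convolution of $\psi$ with the reflection of $K^0$. The contribution of $h$ converges for the same reason. So this sum converges to $u(\psi)$.

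*Step 5: continuous time.* It remains to compare the sum with the integral. Write $t_k=k\delta^2$ and $G_k(t)=\mathbf E[G(t)\,|\,\mathcal F_k]$ for $t\ge t_k$. As in Lemma 3.1, the derivatives of $G_k$ with respect to microscopic time are $O(\epsilon^{-C})$, with an exponent $C$ that does not depend on their order. Lagrange interpolation at $J$ nodes gives weights $\pi_l$, with $\sum_l\pi_l=1$, such that
$$\int_{t_k}^{t_{k+1}}G_k(t)\,dt=\delta^2\sum_{l<J}\pi_l\,G_k(t_{k+l})+O(\delta^2\tau^J\epsilon^{-C}).$$
The sum of these errors is negligible for large $J$.

Replacing $G_k$ by $G$ in this identity introduces a term which is centred given $\mathcal F_k$ and is $\mathcal F_{k+J}$-measurable. The conditional variance of $y$ over $J$ steps is bounded, so this term has variance $O(\delta^4\epsilon^{-2\sigma})$. The sum of these terms over $k$ therefore has variance $O(\delta^2\epsilon^{-2\sigma})$, which tends to zero since $\sigma\le1/2$. Hence $\int G\,dt-\delta^2\sum_kG(t_k)\to0$ in probability. ∎

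**Remark 4.2.** When $d=1$, two modifications of (4.2) leave the chain unchanged, and the proof applies to both.

First, we may add to $f_k$ constants of any order $i\ge1$, since $\mathcal B_\epsilon$ annihilates them. By Remark 2.6 we can always arrange that $c_0^{i,0}=0$ for all $i$.

Second, let $q=1$ and let $v'$ be close to $v$. We may use the frame $v'$ and the operator with symbol $\hat A(\omega)-i(v'-v)\sin\omega$, which satisfies (1.4) with $v'$ in place of $v$. This adds to $f_k$ the term $\epsilon^{-1}(v-v')\Gamma u_k$. Up to a negligible error, $\Gamma$ is a bounded convolution of bounded range and total mass $1$, depending continuously on $v'$.

## 5 Identification of the limits

We use two known results. In both, the noise is mollified as in Section 2.4 with $\xi^0=\varsigma\xi$, the initial condition is smooth, and $T$ is arbitrary.

**(a)** For $d=1$, $\int u_0=0$ and $\mathcal P(u)=\mathfrak a u^2$, the solutions of (2.9) converge in law in $C([0,T],C^{-\alpha'})$ for every $\alpha'>1/2$. The limit is the Cole–Hopf solution of (1.1) [Hai13, HS17]. For $\mathfrak a\neq0$ this is $-(\mathfrak D/\mathfrak a)\,\partial_x\log\mathcal Z$, where $\partial_t\mathcal Z=\mathfrak D\partial_x^2\mathcal Z+(\mathfrak a\varsigma/\mathfrak D)\mathcal Z\xi$ in the Itô sense. For $\mathfrak a=0$ the equation is linear.

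**(b)** For $d=3$, let $\mathcal C$ be the covariance function of $(\chi P)*\xi_\delta$. Set $C_1=\mathcal C(0)$, $C_2=2\int\chi P\,\mathcal C^2$, and
$$\mathcal P(u)=-\mathfrak gu^3+(3\mathfrak gC_1-9\mathfrak g^2C_2+\mathfrak m)u .$$
Then the solutions of (2.9) converge in probability in $C([0,T],C^{-\alpha'})$ for $\alpha'\in(1/2,2/3)$. This is [Hai14, Thm 1.15 and Sec. 10.5], combined with the absence of explosion [MW17b]. Our truncation $\chi P$ differs from that of [Hai14] by a smooth function, which changes the constants by convergent amounts. We take the limit as the definition of the solution of (1.2).

In each case we compute the couplings of the mollified equation and show that the chain has the same limiting couplings. Lemma 2.9 then identifies the limit solution and shows that $T^*=\infty$, and Theorem 4.1 concludes the proof.

### 5.1 The conservative case

Here $\rho(i,m)=i\theta+(m-3)/2$, and $\theta=1/(2m_0)$, with $m_0=1$ for Theorem 1.1. The couplings are $c_0^{i,0}$, then $c_0^{i,1}$ for $i\le2m_0$, and $c_0^{i,2}$ for $i\le m_0$.

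In the mollified equation, assign order $m_0$ to $\mathfrak au^2$. Add constants to $\mathcal P$ so that $c_0^{i,0}=0$; this does not change the solution. The symmetry $(x,u)\mapsto(-x,-u)$ gives $c_0^{i,1}=0$. The only remaining non-zero coupling is $c_0^{m_0,2}=\mathfrak a$. For the chain we use Remark 4.2 to arrange that $c_0^{i,0}=0$.

*Proof of Theorem 1.1.* No vertex with $i=1$ has degree greater than $2$, so $Q^{1,2}=0$ and $c_0^{1,2}$ equals its bare value. Without noise, a constant configuration $\varrho$ stays constant and carries the current $J(\varrho)$. Hence $c_0^{1,2}=\frac12J''(\bar\eta)$. Also $v=J'(\bar\eta)$.

It remains to make $c_0^{1,1}$ and $c_0^{2,1}$ vanish. For $|v'-v|\le\gamma^{1/2}$, use the frame $v'$ as in Remark 4.2. Replace the additional term by $-\epsilon^{-1}(w_1+w_2)\Gamma u_k$, where $w_i$ is a free parameter of order $i$.

By Remark 2.6 there are values $w_1(v')$ and $w_2(v')$ for which both couplings vanish. They are continuous in $v'$, and satisfy $|w_i|\le\gamma^i\epsilon^{-O(\kappa)}$ uniformly. By the intermediate value theorem there is $v_L$ with
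$$v_L-v=w_1(v_L)+w_2(v_L).$$
For this choice, the modified equation is the one solved by the chain in the frame $v_L$. The coefficients $c_k$ do not involve the initial condition, so $v_L$ does not depend on it. ∎

*Proof of Theorem 1.2.* We treat $\alpha=\gamma^{m_0-1}$ as one of the parameters $w_l$. Reflection symmetry gives $v=0$. The combined symmetry preserves the current and reverses the sign of the field, so $c_0^{i,1}=0$ for every $i$.

Each term of the effective force at large times is a monomial in $\alpha$, $\gamma$ and $\eta-\bar\eta$. Give these the weights $m_0-1$, $1$ and $1$. The order of the term is then its total weight minus one.

Terms without $\alpha$ do not contribute to $c_0^{i,2}$, because reflection reverses the current. A quadratic term containing $\alpha$ has order at least $m_0$. Equality holds only if it is linear in $\alpha$ and contains no further factor $\gamma$, and hence no noise. So $c_0^{i,2}=0$ for $i<m_0$, and $c_0^{m_0,2}$ can be computed without noise.

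On a constant field the noiseless bare force is constant along the lattice. The odd kernel $K-K_1$ annihilates it at the lattice points, so (2.3) shows that $F_1=F$ on such fields. Thus $c_0^{m_0,2}=\frac12(J^1)''(\bar\eta)$. ∎

### 5.2 The critical point in three dimensions

*Proof of Theorem 1.3.* Here $\theta=\sigma=1/2$ and $\rho(i,m)=(i+m-5)/2$. The couplings with $|k|=1$ vanish by reflection symmetry, for both the chain and the mollified equation. This leaves $b$, and the $c_0^{i,m}$ with $i+m\le5$ and $m\le i+1$.

In (b), assign order $2$ to $-\mathfrak gu^3+3\mathfrak gC_1u$ and order $4$ to the rest. The bounds required in Section 2.4 hold, since $C_1\lesssim\delta^{-1}$ and $C_2\lesssim|\log\delta|$. Let $\varphi=\phi+(\chi P)*\xi_\delta$, with $\phi$ constant. For large times, the parts of $F_1(\phi)$ of orders $2$ and $4$ are
$$-\mathfrak g\,{:}\varphi^3{:}\qquad\text{and}\qquad3\mathfrak g^2\,{:}\varphi^2{:}\,(\chi P)*{:}\varphi^3{:}\;+\;(\mathfrak m-9\mathfrak g^2C_2)\varphi .$$
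By Wick's formula, the part of the expectation of the second expression that is linear in $\phi$ equals $\mathfrak m\phi$. So $c_0^{2,3}=-\mathfrak g$ and $c_0^{4,1}=\mathfrak m$, and all other couplings vanish.

For the chain, the couplings with $m=i+1$ involve no noise. On constant fields, the noiseless dynamic is $\dot\varrho=J(\varrho)$. We have $J(\bar\eta)=J'(\bar\eta)=0$ by the standing assumptions, and $J''(\bar\eta)=0$ by hypothesis. So the noiseless bare force on constants starts with $-\mathfrak g\phi^3$. By (2.3), $c_0^{1,2}=0$ and $c_0^{2,3}=-\mathfrak g$.

All the remaining $c_0^{i,m}$ have $m\le2$ and $m\le i$. For each of these indices, add
$$\hat w_{i,m}\,\gamma^{\,i+1-m}\,(\eta(0)-\bar\eta)^m$$
to $\lambda_{j_0}$. This adds $\hat w_{i,m}\,y(0)^m$ to $\mathfrak r_{j_0,i}$, and is a parameter of the kind allowed in Section 3. By Lemmas 3.1 and 3.2, it does not affect any bare vertex preceding $(i,m)$. Since $A$ annihilates constants and $I_{j_0}=1$, it changes the bare value of $c_0^{i,m}$ by exactly $\epsilon^{\rho(i,m)}\hat w_{i,m}$.

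By Remark 2.6, we can choose the $\hat w_{i,m}$ successively, with $|\hat w_{i,m}|\le\epsilon^{-O(\kappa)}$, so that the couplings take the values found above. At the index $(1,0)$ we also choose $b_L=O(\epsilon^{-O(\kappa)})$ so that $b=0$. The sum of the added terms is $w_L$. Its coefficients tend to zero, because $i+1-m\ge1$. ∎

## Appendix A Symbolic index

| Symbol | Meaning | Section |
|---|---|---|
| $\mathfrak n_j$, $\lambda_j$, $A$ | Jumps, rates and linearised drift | 1.1 |
| $J$, $\varsigma$ | Mean-field current or production, noise strength | 1.1 |
| $\beta$, $\sigma$, $\theta$, $\rho$ | Scaling exponents | 2.1 |
| $\kappa$, $\delta$ | Slack exponent, microscopic scale | 2.1 |
| $F_\mu$, $\Pi_\mu^{i,m}$, $Q_\mu^{i,m}$ | Effective force, its vertices, their derivatives | 2.1 |
| $\mathrm{Loc}$, $c_k^{i,m}$, $b$ | Local part and couplings | 2.1 |
| $\langle f\rangle_T$, $T^*$ | Solution norm, maximal existence time | 2.3 |
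| $\gamma$, $\tau$, $y$ | Noise size, time step, normalised field | 3 |
| $X$, $Y$, $W$ | Increments, normalised increments, Gaussian coordinates | 3 |
| $\mathcal G$, $\mathcal H$ | Change of variables and its inverse | 3.2 |
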